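# Paraunitary completion holds in two variables and fails in six

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unitary matrix extension problem asks whether every unit vector of trigonometric polynomials in $d$ variables is a column of a unitary matrix of trigonometric polynomials. We prove that the answer is yes for $d=2$ and no for every $d\ge 6$. Hence every compactly supported orthonormal scaling function on $\mathbb R^2$ has compactly supported orthonormal wavelets, while some such function on $\mathbb R^6$ has none. Both proofs use a density lemma that loosely resembles the "multiplication trick" of Li, Schicho and Schröcker.

## 1. Introduction

Let $R_d=\mathbb C[z_1^{\pm1},\dots,z_d^{\pm1}]$. The involution $*$ conjugates coefficients and inverts the variables, and on matrices it also transposes. A vector $v\in R_d^n$ is a *unit vector* if $v^*v=1$. A square matrix $U$ is *paraunitary* if $U^*U=I$. We write $\mathbb T$ for the unit circle.

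**Problem.** Is every unit vector a column of a paraunitary matrix over $R_d$?

Equivalently, can every finite orthogonal low-pass filter be completed by finite high-pass filters? Packer and Rieffel [4] discuss this question, and Skopina [5] records it as open.

**Known results.** The best results I know are these.

- The answer is yes for $d=1$ (see Lawton, Lee and Shen [3]).
- Explicit formulas solve the case $n=2$ and the case where $v$ has a zero entry (see [5]).
- An invertible polynomial completion always exists, by the Quillen–Suslin–Swan theorem [7]. Gram–Schmidt then gives a smooth unitary one. So the topological obstructions for continuous filters [4] never apply to polynomial filters.
- A positive definite matrix over $R_d$ equals $G^*G$ for some *rectangular* polynomial matrix $G$ (Dritschel [8]).
- Sathe, Harper and Roy [6] construct compactly supported orthonormal Wannier bases for finite-range projectors in dimension one, and for projectors reducible to nearest-neighbour form. They leave the general case $d>1$ open.

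**New results.**

**Theorem A.** Let $\Bbbk=\mathbb R$ or $\mathbb C$. Every $H\in GL_n(\Bbbk[z^{\pm1},w^{\pm1}])$ that is Hermitian positive definite on $\mathbb T^2$ equals $G^*G$ for some $G\in GL_n(\Bbbk[z^{\pm1},w^{\pm1}])$. Every matrix over this ring with orthonormal columns extends to a paraunitary matrix over this ring.

**Theorem B.** Let $n=4k+1$ with $k\ge1$, and let $d\ge n+1$. Some unit vector in $R_d^n$ is not a column of any paraunitary matrix. In particular, this happens for $n=5$ and $d=6$.

**Corollary C.**

1. For every integer dilation matrix on $\mathbb R^2$, a multiresolution analysis with a compactly supported orthonormal scaling function has compactly supported orthonormal wavelets. On $\mathbb R^6$ this fails for some complex-valued scaling function and some dilation $M$ with $|\det M|=5$.
2. The range of every translation-invariant finite-range orthogonal projector on $\ell^2(\mathbb Z^2;\mathbb C^n)$ has an orthonormal basis consisting of all lattice translates of finitely many finitely supported vectors. This fails on $\ell^2(\mathbb Z^6;\mathbb C^5)$.

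I do not decide the cases $3\le d\le5$, nor the restricted problems for $d\ge3$ with $n=2^d$ or with real coefficients. I give no degree bounds.

**Method.** Li, Schicho and Schröcker [1], building on [2], exhibit a translational motion polynomial that is not a product of rotations but becomes one after multiplication by a real polynomial. Our setting is loosely similar, in that rotations can imitate unipotent transformations, at the price of a real polynomial factor without real zeros. Lemma 1 is the precise statement.

In two variables it removes the poles of a rational factorization. In higher dimension it transplants a Witt class from an indefinite quadric to a sphere, where the class obstructs completion. Passing from unipotent elements to global statements follows the pattern of Eichler–Kneser strong approximation.

## 2. A density lemma

Let $\Bbbk=\mathbb R$ or $\mathbb C$, and let $c\in\mathbb C^\times$ with $|c|\ne1$. Let $p\in\Bbbk[w]$ be the minimal polynomial of $c$, and let $K_p$ be the completion of $\Bbbk(w)$ at $p$. Then $p$ and $p^*$ are coprime, and $F=pp^*$ is positive on $\mathbb T$. Put
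$$\Gamma_p=\left\{\begin{pmatrix}a&-b^*\\ b&a^*\end{pmatrix}: a,b\in\Bbbk[w^{\pm1},1/F],\ aa^*+bb^*=1\right\}.$$
The elements of this group are quaternion-valued trigonometric polynomials of norm $F^{2m}$, divided by $F^m$.

**Lemma 1.** $\Gamma_p$ is dense in $SL_2(K_p)$.

*Proof.* Fix $\alpha\in K_p^\times$ and integers $M\gg N\gg0$. By the Chinese remainder theorem, choose $a_0\in\Bbbk[w^{\pm1},1/F]$ such that $a_0-\alpha$ and $a_0^*-\alpha^{-1}$ have valuation at least $M$ at $p$.

Approximate $a_0/F^M$ uniformly on $\mathbb T$ by $g\in\Bbbk[w^{\pm1}]$, so closely that $a=a_0-F^Mg$ satisfies $|a|<1$ on $\mathbb T$. This $a$ satisfies the same congruences as $a_0$.

The self-adjoint element $1-aa^*$ has valuation at least $2N$ at $p$, hence also at $p^*$. So $1-aa^*=F^{2N}h$, where $h$ is a Laurent polynomial positive on $\mathbb T$. By the Fejér–Riesz theorem, $h=b_0b_0^*$ over $\Bbbk$. Taking $b=F^Nb_0$ gives elements of $\Gamma_p$ arbitrarily close to $\operatorname{diag}(\alpha,\alpha^{-1})$.

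The closure of $\Gamma_p$ therefore contains the diagonal torus. It also contains $SO(2)$, so it contains $SL_2(\mathbb R)$ by singular value decomposition. Conjugating the elementary matrices $e_{12}(1)$ and $e_{21}(1)$ by the torus gives all $e_{12}(\alpha^2)$ and $e_{21}(\alpha^2)$. Every element of $K_p$ is a difference of two squares, so these generate $SL_2(K_p)$. ∎

## 3. Proof of Theorem A

The determinant of $H$ is a positive unit, hence a constant. Scale $H$ so that $\det H=1$. Put $K=\Bbbk(w)$.

**Step 1: a factorization with denominators in $w$.** Birkhoff factorization over the field $K$ gives
$$H=H_-\operatorname{diag}(z^{\kappa_1},\dots,z^{\kappa_n})H_+,\qquad H_\pm\in GL_n(K[z^{\pm}]),\qquad \textstyle\sum\kappa_l=0,$$
where $K[z^+]=K[z]$ and $K[z^-]=K[z^{-1}]$. For $x=H_+^{-1}e_l$ we have $x^*Hx\in z^{\kappa_l}K[z^{-1}]$. Its constant term in $z$ is positive for almost all $w\in\mathbb T$. Thus every $\kappa_l\ge0$, and so all $\kappa_l$ vanish.

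Renormalize to $H=H_-DH_+$ with $D\in GL_n(K)$ and $H_+(0)=H_-(\infty)=I$. This factorization is unique, so $H_-=H_+^*$ and $D=D^*$. The matrix $D$ is positive definite at almost all $w\in\mathbb T$. Diagonalize it as a Hermitian form over $K$, and apply Fejér–Riesz to the diagonal entries after clearing denominators. This gives $H=G^*G$ with $G\in GL_n(K[z^{\pm1}])$. Since $\det G$ is unitary, we may divide a row by it and assume $\det G=1$.

**Step 2: removing the poles.** The matrix $G$ is bounded on $\mathbb T^2$, so its coefficients have no poles at $w\in\mathbb T$. Suppose they have a pole at $c\in\mathbb C^\times$, with minimal polynomial $p$.

The ring $K[z^{\pm1}]$ is Euclidean, so $G$ is a product of elementary matrices $e_{ij}(az^m)$ with $a\in K$. Each is the conjugate of $e_{ij}(a)$ by a diagonal matrix of monomials, which is paraunitary. Replace each $e_{ij}(a)$ by a close approximation from $\Gamma_p$, acting on coordinates $i,j$. We obtain
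$$U\in SL_n(\Bbbk[z^{\pm1},w^{\pm1},1/F]),\qquad U^*U=I,$$
such that $G_1=U^{-1}G$ is $p$-adically close to $I$. In particular $G_1$ is regular at $p$.

We have $G_1^*G_1=H$ and $\det G_1=1$. Hence $G_1^*=HG_1^{-1}$ is regular at $p$, which means that $G_1$ is regular at $p^*$. No other poles in $\mathbb C^\times$ were introduced. After finitely many repetitions, $G$ is a Laurent polynomial matrix.

**Step 3: completion.** Let $P$ be a Hermitian projector over $\Bbbk[z^{\pm1},w^{\pm1}]$. Its image is free [7]. Being an orthogonal direct summand, it has an invertible, positive definite Gram matrix. By Steps 1 and 2 it has an orthonormal basis. If $C^*C=I$, apply this to $P=I-CC^*$. ∎

## 4. Witt groups and spinors

Let $A_d\subset R_d$ be the ring of $*$-invariants. Write $z_l=c_l+is_l$ with $c_l,s_l\in A_d$. Then $\operatorname{Spec}A_d=T^d$, where $T$ is the real curve $c^2+s^2=1$. This curve is $\mathbb P^1_{\mathbb R}$ minus one point with residue field $\mathbb C$.

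A *space* is a finitely generated projective module with a nondegenerate symmetric bilinear form. We use the following standard facts about Balmer's Witt groups $W^i$ of smooth quasi-projective varieties over $\mathbb R$ or $\mathbb C$.

- **(W1)** They are 4-periodic in $i$, and are modules over the usual Witt ring $W=W^0$. Pullback along a Zariski locally trivial bundle of affine spaces is an isomorphism [9].
- **(W2)** A proper map $M\to N$ has a pushforward $W^{i+\dim M}(M,\omega_M)\to W^{i+\dim N}(N,\omega_N)$, and twists by squares of line bundles can be removed. Pushforward is functorial and satisfies the projection formula. It commutes with flat pullback and, for closed embeddings, with transversal pullback. For finite étale maps it is the trace transfer [10, 11].
- **(W3)** Let $j:Z\to M$ be a smooth closed subvariety of codimension $r$. An *orientation* is a trivialization of the determinant of its conormal bundle. Given one, there is a long exact sequence [9, 12]
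$$\cdots\to W^{i-r}(Z)\xrightarrow{j_*}W^i(M)\to W^i(M\setminus Z)\to\cdots.$$
- **(W4)** For the complex torus $T^d_{\mathbb C}$, we have $W^i=0$ unless $4\mid i$. The group $W(T^d_{\mathbb C})$ is an $\mathbb F_2$-vector space with basis $\langle z^a\rangle$, $a\in\{0,1\}^d$ [13].

Sign conventions in these statements will not matter.

**Lemma 2 (excision).** Let $A$ be a smooth real algebra, $f\in A$, and $\hat A$ the $f$-adic completion. Let $M_1,\dots,M_4$ be spaces over $A$. Suppose we have isometries $M_1\cong M_2$ and $M_3\cong M_4$ over $A_f$, and isometries $M_1\cong M_3$ and $M_2\cong M_4$ over $\hat A$. If the resulting square commutes over $\hat A_f$, then
$$[M_4]-[M_3]=[M_2]-[M_1]\quad\text{in }W(A).$$

*Proof.* Put $M=M_1\perp-M_2\perp-M_3\perp M_4$. Over $\hat A_f$ it is $M_1\otimes\langle1,-1,-1,1\rangle$. The graphs of the isometries, with one sign changed, give Lagrangians of $M$ over $A_f$ and over $\hat A$. They correspond to the real isotropic planes
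$$\ell=\operatorname{span}(e_1+e_2,\ e_3+e_4),\qquad \ell'=\operatorname{span}(e_1+e_3,\ e_2-e_4).$$
These planes are transversal, so they lie in the same ruling. A copy of $SL_2(\mathbb R)\subset SO(2,2)$ acts transitively on that ruling. Hence there is a polynomial path $g(s)$ in $SO(2,2)$ with $g(0)=1$ and $g(1)\ell=\ell'$.

By formal gluing [18], we can patch $M\otimes A_f[s]$ and $M\otimes\hat A[s]$ along $g(s)$ to get a space over $A[s]$. At $s=0$ it is $M$. At $s=1$ the Lagrangians patch, so its class is zero. Now apply (W1). ∎

**Spinors.** Let $(V,q)$ be a real quadratic space with $q(u)=\langle u,u\rangle$. In its Clifford algebra we use the convention $u^2=q(u)$. Let $S$ be a Clifford module with a nondegenerate symmetric form for which vectors act self-adjointly.

Over any real algebra, a vector $u$ with $q(u)=1$ splits $S$ into orthogonal $\pm1$-eigenspaces $S^\pm(u)$. An element $g$ of the spin group gives isometries $S^\pm(u)\cong S^\pm(g\cdot u)$.

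If $q(\varepsilon)=\langle\varepsilon,u\rangle=0$, then $E(\varepsilon,u)=1+\frac12\varepsilon u$ lies in the spin group. We have $E(\varepsilon,u+u')=E(\varepsilon,u)E(\varepsilon,u')$, and the action on vectors is the Eichler transformation
$$E(\varepsilon,u)\cdot x=x+\langle u,x\rangle\varepsilon-\langle\varepsilon,x\rangle u-\tfrac12q(u)\langle\varepsilon,x\rangle\varepsilon.\tag{1}$$

A homomorphism from a simply connected semisimple group to $SO(V)$ lifts uniquely to $\operatorname{Spin}(V)$. We use these lifts without further comment.

## 5. A curve without real points

From now on put $r=4k$, $n=r+1$, $A=A_n$ and $X=T^n$. Define $\nu_1,\nu_2,\nu_3\in A$ by
$$\nu_1+i\nu_2=z_3(c_1+is_1c_2),\qquad \nu_3=s_1s_2.$$
Then $\nu_1^2+\nu_2^2+\nu_3^2=1$. Geometrically, $\nu$ is the endpoint of a spherical chain with three revolute joints. Put
$$t=-\nu_1,\qquad \xi=\nu_2+i\nu_3,\qquad f=t-3,\qquad\text{so that }\ \xi\xi^*=1-t^2.$$

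Let $O=\mathbb R[x,y]/(x^2+y^2+1)$, $Y=\operatorname{Spec}O$ and $\zeta=x+iy$. Then $\zeta\zeta^*=-1$ and $O\otimes\mathbb C=\mathbb C[\zeta^{\pm1}]$. The ring $O$ is a principal ideal domain, because the Picard group of the projective conic is generated by its point at infinity. Its units are $\mathbb R^\times$.

Define a $*$-homomorphism $h:R_n\to\mathbb C(\zeta)$ by
$$z_1\mapsto\zeta^2,\qquad z_2\mapsto\frac{(x+i)(y+i)}{xy},\qquad z_3\mapsto\frac{\zeta^*+1-i}{\zeta+1+i},\qquad z_l\mapsto1\quad(l>3).\tag{2}$$
Each image $u$ satisfies $uu^*=1$. Let $I$ be the kernel of $h$ on $A$, and let $j:Z=\operatorname{Spec}A/I\to X$ be the inclusion.

**Lemma 3.** The map $h$ identifies $Z$ with a nonempty open subset of $Y$. We have $f\in I$. Every orientation of $Z$ has the form $p_1\wedge\dots\wedge p_r$ for a basis of $I/I^2$ with $p_1=f$.

*Proof.* Under $h$ we have $c_1\mapsto x^2-y^2$, $s_1\mapsto2xy$ and $s_1z_2\mapsto2(xy-1)+2i(x+y)$. Therefore
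$$c_1+is_1c_2\ \mapsto\ \zeta^2-2i=(\zeta-1-i)(\zeta+1+i).$$
Multiplication by $h(z_3)$ replaces the second factor by its conjugate, and
$$(\zeta-1-i)(\zeta^*+1-i)=-3+2i(y-x).$$
Thus $h(\nu)=(-3,\ 2(y-x),\ 2(x+y))$. So $f\in I$ and $O\subset h(A)\subset\operatorname{Frac}O$. As $O$ is principal and $h(A)$ is finitely generated, $h(A)$ is a localization of $O$ at one element.

Let $\partial_l$ be differentiation in the angle of $z_l$. From $t=s_1c_2s_3-c_1c_3$ we get
$$t^2+(\partial_1t)^2=1-s_2^2s_3^2,\qquad t^2+(\partial_3t)^2=1-s_1^2s_2^2,\qquad \partial_2t=-s_1s_2s_3.$$
At a complex point with $t=3$ and $\partial_1t=\partial_3t=0$, all of $s_1,s_2,s_3$ are nonzero, so $\partial_2t\ne0$. Hence $df$ vanishes nowhere on $Z$.

So $f$ is a unimodular element of the rank $r$ projective module $I/I^2$ over the principal ideal domain $A/I$. It extends to a basis. Rescaling $p_r$ gives any orientation. ∎

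Let $z=e^{2i\theta}$ be the coordinate on one more copy of $T$. Let
$$L=A_1\cos\theta+A_1\sin\theta$$
be the Möbius line bundle, with the form $(a,b)\mapsto ab$. Put $\mu=[L]-1\in W(T)$. Rotation by $\theta$ gives $L\perp L\cong\langle1,1\rangle$, so $2\mu=0$. Over $\mathbb C$, the module $L$ is generated by $e^{i\theta}$, so $L_{\mathbb C}=\langle z\rangle$.

Fix a trivialization of $\omega_T$ and an isomorphism $\omega_{\mathbb P^1}\cong\mathcal O(-1)^{\otimes2}$. These remove the twists in (W2).

**Lemma 4.** If $\beta\in W^i((\mathbb P^1)^a\times T^m)$ vanishes on $T^a\times T^m$, then its pushforward to $T^m$ is zero.

*Proof.* We first show that the transfer $W^i(T^d_{\mathbb C})\to W^i(T^d)$ is zero for all $i$ and $d$. By (W4), it suffices to consider $\langle u\rangle$ for a monomial $u$. Its transfer is the rank two $A_d$-module $R_d$ with the form $(b,b')\mapsto ubb'+(ubb')^*$. The submodule $\{b:b^*=iub\}$ is the fixed module of a conjugate-linear involution, so it is a direct summand of rank one. It is totally isotropic, so the transfer vanishes.

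Now push $\beta$ forward along the first factor $\mathbb P^1$ to get a class $\beta'$. Put $M=T^{a-1}\times T^m$. The complement of $T\times M$ in $\mathbb P^1\times M$ is $M_{\mathbb C}$. By (W3), the restriction of $\beta$ to $\mathbb P^1\times M$ is a pushforward from $M_{\mathbb C}$. By (W2), $\beta'|_M$ is therefore a transfer, so it is zero. Induction on $a$ finishes the proof. ∎

**Proposition 5.** For some orientation of $Z$, the class $\alpha=j_*(1)\in W^r(X)=W(X)$ satisfies $\alpha\mu\ne0$ in $W(X\times T)$.

*Proof.* The map $z_1=\zeta^2:Y\to T$ is finite étale of degree two. Use it to trivialize $\omega_Y$. The other $r$ coordinates in (2) extend to morphisms $Y\to\mathbb P^1$. Together they give a finite morphism
$$\bar j:Y\to(\mathbb P^1)^r\times T,\qquad \bar j^{-1}(X)=Z.$$
Put $\beta=\bar j_*(1)$. Since $\operatorname{Pic}Z=0$, the restriction $\beta|_X$ equals $j_*(1)$ for some orientation of $Z$.

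The pushforward of $\beta$ to $T$ is the trace form of $Y\to T$. Over $\mathbb C$, in the basis $1,\zeta$, this form is $\langle2,2z_1\rangle$. So the pushforward of $\beta\mu$ to $T^2$ has complexification
$$\langle1\rangle+\langle z_1\rangle+\langle z\rangle+\langle z_1z\rangle.$$
This is nonzero by (W4). Lemma 4 shows that $\beta\mu$ does not vanish on $X\times T$. ∎

## 6. Approximation along $f=0$

Let $\mathbb H=\mathbb C\oplus\mathbb C\mathbf j$ be the quaternions. Let
$$V=\mathbb Re_0\oplus\mathbb H^{2k},$$
a Euclidean space of dimension $2r+1$.

In $\mathbb H\otimes O$ put $\mathbf j'=\zeta\mathbf j$. This element anticommutes with $i$ and satisfies $\mathbf j'^2=1$. So the real subalgebra $\mathbb H'=\mathbb C\oplus\mathbb C\mathbf j'$ is isomorphic to $M_2(\mathbb R)$, by
$$i\mapsto\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad \mathbf j'\mapsto\begin{pmatrix}1&0\\0&-1\end{pmatrix}.\tag{3}$$
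The norm becomes the determinant. The real subspace
$$V'=\mathbb Re_0\oplus\mathbb H'^{\,2k}\subset V\otimes O$$
has signature $(r+1,r)$, and $V'\otimes O=V\otimes O$.

Let $\varepsilon_{2l-1},\varepsilon_{2l}$ be the matrix units $E_{11},E_{12}$ of the $l$-th copy of $\mathbb H'$. Choose multiples $\delta_1,\dots,\delta_r$ of the remaining matrix units such that $(\varepsilon_l,\delta_l)$ are mutually orthogonal hyperbolic pairs with $\langle\varepsilon_l,\delta_l\rangle=1$.

Let $\hat A$ be the $f$-adic completion of $A$, and put $B=\hat A[1/f]$. Give $B$ the topology in which the sets $f^N\hat A$ form a neighbourhood basis of zero. Then $A_f$ is dense in $B$, and $A_f\cap\hat A=A$.

Let $\rho=\sqrt{t^2-1}\in\mathbb R[[f]]$, with constant term $2\sqrt2$. Since $\xi\xi^*=-\rho^2$, the assignment $\zeta\mapsto\xi/\rho$ defines a homomorphism $O\to\hat A$. We use it to identify $V'\otimes\hat A=V\otimes\hat A$.

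Let $\Lambda$ be the closure of $\operatorname{Spin}(V)(A_f)$ in $\operatorname{Spin}(V)(B)$. It is a subgroup.

**Proposition 6.** If $\varepsilon\in\{\varepsilon_1,\delta_1\}$ and $u\in V\otimes B$ is orthogonal to $\varepsilon_1$ and $\delta_1$, then $E(\varepsilon,u)\in\Lambda$.

*Proof.* **Step 1: $\Lambda$ contains $SL_2(\mathbb R((f)))$, acting by left multiplication on the first copy of $\mathbb H'$.**

Apply Lemma 1 with $\Bbbk=\mathbb R$ and $c=3+2\sqrt2$, and substitute $w^{\pm1}=t\pm\rho$. Then $F=-2cf$ and $K_p=\mathbb R((f))$.

For an element of $\Gamma_p$, write $a=a_0+\rho a_1$ and $b=b_0+\rho b_1$ with $a_l,b_l\in\mathbb R[t,1/f]$. Consider the quaternion
$$(a_0+ib_0)+(a_1+ib_1)\,\xi\mathbf j\ \in\ \mathbb H\otimes A_f.$$
Its norm is $aa^*+bb^*=1$, so left multiplication by it defines an element of $\operatorname{Spin}(V)(A_f)$. Since $\xi\mathbf j=\rho\mathbf j'$, the identification (3) turns it back into the given element of $\Gamma_p$. Lemma 1 now proves the claim. (Matrices of this shape are familiar from quantum signal processing [17].)

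**Step 2: $\Lambda$ contains the identity component of $\operatorname{Spin}(V')(\mathbb R)$.**

Write $V'=V_+\oplus V_-$, where $V_+=\mathbb Re_0\oplus\mathbb C^{2k}$ and $V_-=(\mathbb C\mathbf j')^{2k}$. The group $\Lambda$ contains three connected Lie subgroups of $\operatorname{Spin}(V')(\mathbb R)$:

- $\operatorname{Spin}(V_+)$;
- $SU(2k)$, whose action on $(\mathbb C\mathbf j)^{2k}$ commutes with $\zeta$ and so preserves $V_-$;
- the group $SL_2(\mathbb R)$ from Step 1.

The Lie algebra of the third contains left multiplication by $\mathbf j'$. This is a nonzero element of the summand $V_+\otimes V_-$ of $\mathfrak{so}(V')$. That summand is irreducible under the first two groups, and it generates $\mathfrak{so}(V')$. So the three subgroups generate the identity component.

**Step 3: arbitrary coefficients.**

Consider ordered pairs $(\varepsilon,\varepsilon')$ in $V'$ that span a totally isotropic plane. By Witt's theorem, $O(V')$ acts transitively on them. So does its identity component, because a stabilizer contains $O(r-1,r-2)$, which meets every component. By Step 2, the set
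$$\mathfrak c=\{b\in B: E(\varepsilon,b\varepsilon')\in\Lambda\}$$
is therefore independent of the pair. It is a closed additive subgroup of $B$.

By (1), the lift of left multiplication by $e_{12}(b)$ is $E(\varepsilon_1,-2b\varepsilon_2)$. So Step 1 gives $\mathbb R((f))\subset\mathfrak c$.

Again by (1), conjugation by $E(\varepsilon_4,b\delta_1)$ sends $E(\varepsilon_3,a\varepsilon_1+a'\varepsilon_2)$ to $E(\varepsilon_3,a\varepsilon_1+a'\varepsilon_2+ab\varepsilon_4)$. Thus
$$E(\varepsilon_3,a\varepsilon_1+a'\varepsilon_2)\in\Lambda\ \text{ and }\ b\in\mathfrak c\quad\Longrightarrow\quad ab\in\mathfrak c.\tag{4}$$
Taking $a'=0$ shows that $\mathfrak c$ is a ring.

Right multiplication by $z_l$ on the first copy of $\mathbb H$ lifts to $\operatorname{Spin}(V)(A)$. It conjugates $E(\varepsilon_3,\varepsilon_1)$ to $E(\varepsilon_3,c_l\varepsilon_1-s_l\varepsilon_2)$. By (4), $c_l\in\mathfrak c$. Using $iz_l$ in place of $z_l$ gives $s_l\in\mathfrak c$.

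So $\mathfrak c$ contains $A_f$, and hence $\mathfrak c=B$. Finally, the orthogonal complement of $\varepsilon_1,\delta_1$ in $V'$ is spanned by isotropic vectors. Additivity of $E(\varepsilon,\cdot)$ completes the proof. ∎

## 7. Realizing $\alpha$ by a map to the sphere

Since $\dim V=8k+1$, the Clifford algebra of $V$ is $M_{2^r}(\mathbb R)\times M_{2^r}(\mathbb R)$. The same holds for the split form $V'$. Let $S$ be an irreducible Euclidean Clifford module for $V$, with vectors acting self-adjointly.

**Lemma 7.** There is a real Clifford module $S'$ for $V'$, with a nondegenerate symmetric form making vectors self-adjoint, and a Clifford-linear isometry $\iota:S'\otimes O\to S\otimes O$.

*Proof.* The two Clifford algebras coincide over the domain $O$, so their central idempotents agree. Let $S'$ be the irreducible module belonging to the same idempotent as $S$. Morita equivalence and $\operatorname{Pic}O=0$ give a module isomorphism $\iota$.

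By Schur's lemma, the real bilinear forms on $S'$ that make vectors self-adjoint form a vector space of dimension at most one. So the form pulled back by $\iota$ is an $O$-multiple of a real form. It is nondegenerate, so the multiplier lies in $O^\times=\mathbb R^\times$. ∎

**Proposition 8.** There are $\varphi\in V\otimes A$ with $q(\varphi)=1$ and an odd integer $m$ such that
$$[S^+(\varphi)]-[S^+(e_0)]=m\alpha\quad\text{in }W(A).$$

*Proof.* **Step 1: the split quadric.** Let $Q\subset V'$ be the quadric $q=1$. In the coordinates $\sum P_l\varepsilon_l+\sum P'_l\delta_l+\tau e_0$ its equation is
$$2\textstyle\sum_lP_lP'_l+\tau^2=1.$$
Let $\Pi=\{P=0,\ \tau=-1\}\cong\mathbb A^r$. It has codimension $r$, and we orient it by $P_1\wedge\dots\wedge P_r$. This decomposition of $Q$ is taken from [15].

The map $P:Q\setminus\Pi\to\mathbb A^r$ is smooth. It is a bundle of affine spaces over $\mathbb A^r\setminus0$, and its fibre over $0$ is an affine space. By (W1), (W3) and the five lemma, $W(Q\setminus\Pi)=W(\mathbb R)$.

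Let $u$ be the tautological vector on $Q$, and put $\gamma=[S'^+(u)]-[S'^+(e_0)]$. This class vanishes at the point $e_0\in Q\setminus\Pi$, hence on all of $Q\setminus\Pi$. By (W3), it is the pushforward of an integer $m\in W(\Pi)=\mathbb Z$.

Suppose $m$ were even. Then $\gamma_{\mathbb C}=0$. Since $O(N,\mathbb C)$ retracts to $O(N)$, a complex orthogonal bundle determines a real topological bundle. Hyperbolic spaces give realifications of complex bundles. So the class of $\gamma_{\mathbb C}$ in $KO(Q(\mathbb C))$ would be a realification.

A complex point of $Y$ identifies $(V',S')_{\mathbb C}$ with $(V,S)_{\mathbb C}$. Restrict to the unit sphere $S^{8k}\subset V$. There our class is the reduced real half-spinor bundle, which generates $\widetilde{KO}(S^{8k})=\mathbb Z$. But the realifications form the subgroup $2\mathbb Z$ [14]. Hence $m$ is odd.

**Step 2: a map $X\to Q$.** By Lemma 3, choose $p_1=f,p_2,\dots,p_r\in I$ giving a basis of $I/I^2$ and the orientation of Proposition 5. By Nakayama's lemma there is $\eta\in I$ with $(1-\eta)I\subset(p_1,\dots,p_r)$. Then $I=(p_1,\dots,p_r,\eta)$, and $2\eta(1-\eta)=\sum p_lp'_l$ for some $p'_l\in A$. The vector
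$$\varphi'=\textstyle\sum p_l\varepsilon_l+\sum p'_l\delta_l+(2\eta-1)e_0\ \in\ V'\otimes A$$
defines a morphism $X\to Q$. It is transversal to $\Pi$, with inverse image $Z$ and the chosen orientation. By (W2),
$$[S'^+(\varphi')]-[S'^+(e_0)]=m\alpha.\tag{5}$$

**Step 3: transplanting to $V$.** Write $\varphi'=f\varepsilon_1+p'_1\delta_1+u'$ with $u'$ orthogonal to $\varepsilon_1,\delta_1$. Put
$$g=E\big(\delta_1,(e_0-u')/f\big)\,E(\varepsilon_1,fe_0)\ \in\ \operatorname{Spin}(V')(A_f).$$
By (1), the right factor sends $e_0$ to $e_0+f\varepsilon_1$. The left factor sends this to $f\varepsilon_1+u'+b\delta_1$ for some $b$. Comparing norms gives $b=p'_1$. Thus $g\cdot e_0=\varphi'$.

By Proposition 6, $g\in\Lambda$. The subgroup $\operatorname{Spin}(V)(\hat A)$ is open, so there are $U\in\operatorname{Spin}(V)(A_f)$ and $\kappa\in\operatorname{Spin}(V)(\hat A)$ with $U=\kappa g$. Define
$$\varphi=U\cdot e_0=\kappa\cdot\varphi'.$$
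Its coordinates in $V$ lie in $A_f\cap\hat A=A$, and $q(\varphi)=1$.

Over $A_f$ we have the isometries
$$g:S'^+(e_0)\to S'^+(\varphi'),\qquad U:S^+(e_0)\to S^+(\varphi).$$
Over $\hat A$ we have the isometries
$$\iota:S'^+(e_0)\to S^+(e_0),\qquad \kappa\iota:S'^+(\varphi')\to S^+(\varphi).$$
They commute over $B$, because $\kappa\iota g=\kappa g\iota=U\iota$. Lemma 2 and (5) give the result. ∎

## 8. Proof of Theorem B

It suffices to treat $d=n+1$, since any further variables in a completion can be set equal to $1$.

Regard $\mathbb C^n$ as a Euclidean space of dimension $2n=2r+2$. Let $e_1,\dots,e_n$ be its standard complex basis, and put $e=e_1$. Identify $V$ with the real orthogonal complement of $e$. Then $\varphi$ is a unit vector in $R_n^n$ with $e^*\varphi+\varphi^*e=0$.

With the new variable $z=z_{n+1}=e^{2i\theta}$, define
$$\boxed{\ v=\frac{z+1}{2}\,e+\frac{z-1}{2i}\,\varphi\ }\ =\ e^{i\theta}(\cos\theta\;e+\sin\theta\;\varphi).$$
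This is a unit vector in $R_{n+1}^n$. (Suspension formulas of this kind go back to Loday [16].)

Make $\Delta=S\oplus S$ a Clifford module for $\mathbb C^n=\mathbb Re\oplus V$ by letting $\lambda e+u$ act as $\begin{pmatrix}\lambda&u\\u&-\lambda\end{pmatrix}$. Then $\Delta^+(e)=S\oplus0$, which we identify with $S$.

**If $v$ can be completed, then $[\Delta^+(v)]=[S]$.** Put $v$ in the first column of a paraunitary matrix, and divide another column by the determinant. This gives an $A_{n+1}$-point of the real algebraic group $SU(n)$ that sends $e$ to $v$. Its lift to $\operatorname{Spin}(2n)$ gives an isometry $S\otimes A_{n+1}\cong\Delta^+(v)$.

**Computation of $[\Delta^+(v)]$.** Let $A'=A_{n+1}[\cos\frac\theta2,\sin\frac\theta2]$. This is a Galois extension of $A_{n+1}$ with group $\mathbb Z/4$, generated by $\sigma:\theta\mapsto\theta+\pi$. In $\operatorname{Spin}(2n)(A')$ put
$$G=\prod_{l=1}^n\Big(\cos\tfrac\theta2+\sin\tfrac\theta2\,(ie_l)e_l\Big)\cdot\Big(\cos\tfrac\theta2+\sin\tfrac\theta2\,\varphi e\Big).$$
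The last factor sends $e$ to $\cos\theta\,e+\sin\theta\,\varphi$. The product before it acts as multiplication by $e^{i\theta}$. Hence $G\cdot e=v$, and $G$ is an isometry $S\otimes A'\to\Delta^+(v)\otimes A'$.

Let $\omega=\prod_l(ie_l)e_l$ be the volume element. It commutes with even elements, so
$$\sigma(G)=G\,\omega\varphi e.$$
We have $\omega=\pm\omega_Ve$, where the volume element $\omega_V$ of $V$ acts on $S$ as $\pm1$. Since $e\varphi e=-\varphi$, the element $\omega\varphi e$ acts on $S\oplus0$ as $\pm\varphi$, with a fixed sign.

Thus, for $s\in S\otimes A'$, the element $Gs$ is $\sigma$-invariant exactly when $\sigma(s)=\pm\varphi s$. The $+1$- and $-1$-eigenmodules of $\sigma$ on $A'$ are $A_{n+1}$ and the pullback of $L$. Taking invariants gives an isometry
$$\Delta^+(v)\ \cong\ S^\pm(\varphi)\ \perp\ \big(S^\mp(\varphi)\otimes L\big).$$
Since $S^+(\varphi)\perp S^-(\varphi)=S\otimes A$, we obtain
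$$[\Delta^+(v)]-[S]=[S^\mp(\varphi)]\,\mu.$$

The spaces $S^\pm(e_0)$ are Euclidean of dimension $2^{r-1}$. By Proposition 8, the two classes $[S^\pm(\varphi)]$ are $2^{r-1}\pm m\alpha$, with $m$ odd. Since $2\mu=0$, Proposition 5 gives
$$[\Delta^+(v)]-[S]=\alpha\mu\ne0.$$
So $v$ cannot be completed. ∎

## 9. Proof of Corollary C

Under the Fourier transform, translation-invariant finite-range projectors become Hermitian projectors over $R_d$. Part 2 therefore follows from Step 3 of Section 3, and from Theorem B applied to $I-vv^*$.

For part 1, let $\phi$ be a compactly supported orthonormal scaling function for a dilation $M$, with multiresolution spaces $\mathcal V_0\subset\mathcal V_1$. Put $n=|\det M|$. Expand in the orthonormal basis $\sqrt n\,\phi(M\cdot-a)$, $a\in\mathbb Z^d$, and group the coefficients by cosets of $M\mathbb Z^d$. This identifies $\mathcal V_1$ with $L^2(\mathbb T^d)^n$. Integer translations become multiplication by monomials, and the compactly supported functions become exactly $R_d^n$.

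The function $\phi$ becomes a unit vector $u$. Compactly supported wavelets, whose translates form an orthonormal basis of $\mathcal V_1\ominus\mathcal V_0$, are then exactly the remaining columns of a paraunitary completion of $u$. Theorem A settles $d=2$.

For $d=6$, take $v$ from Theorem B with $n=5$. We first move $v$ close to the constant vector $u^0=5^{-1/2}(1,\dots,1)$.

Let $\mathcal G$ be the uniform closure in $C(\mathbb T^6,SU(5))$ of the paraunitary matrices of determinant one. By the Trotter formulas, the continuous maps $N:\mathbb T^6\to\mathfrak{su}(5)$ with $\exp(\mathbb RN)\subset\mathcal G$ form a closed Lie algebra. It contains $aE_{ij}-a^*E_{ji}$ whenever $i\ne j$ and $a$ is a constant multiple of a monomial. By density and taking brackets, it is all of $C(\mathbb T^6,\mathfrak{su}(5))$. So $\mathcal G$ contains the identity component.

The map $v:\mathbb T^6\to S^9$ is null-homotopic. By homotopy lifting, an element of that component sends $v$ to $u^0$. Hence there is a paraunitary $U$ such that $u=Uv$ satisfies
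$$\sup_{\mathbb T^6}|u-u^0|<\tfrac12,\qquad u(1,\dots,1)=u^0.$$
The second condition is arranged by a small constant unitary correction. Like $v$, the vector $u$ has no completion.

Take $M(x_1,\dots,x_6)=(5x_6,x_1,\dots,x_5)$, and define the mask
$$m_0(\omega)=5^{-1/2}\sum_{l=0}^4e^{-il\omega_1}\,u_{l+1}\big(e^{-iM^{\mathsf T}\omega}\big).$$
It satisfies $m_0(0)=1$, and $u^*u=1$ is its quadrature mirror identity. For $|\omega_1|\le\pi/5$,
$$|m_0(\omega)|>\Big|\tfrac15\sum_{l=0}^4e^{-il\omega_1}\Big|-\tfrac12\ \ge\ \frac1{5\sin(\pi/10)}-\frac12>0.$$
This strip contains $(M^{\mathsf T})^{-j}[-\pi,\pi]^6$ for every $j\ge1$. Cohen's criterion (see [19]) says that a normalized polynomial quadrature mirror mask with no zeros on these sets generates a compactly supported orthonormal scaling function. This scaling function corresponds to $u$, so its multiresolution analysis has no compactly supported orthonormal wavelets. ∎
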